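\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand\RR{\mathbb R}
\newcommand\ZZ{\mathbb Z}
\newcommand\HH{\mathbb H}
\newcommand\TT{\mathbb T}
\newcommand\cP{\mathcal P}
\newcommand\cU{\mathcal U}
\newcommand\cA{\mathcal A}
\newcommand\cI{\mathcal I}

\title[Surface tension of random hives]{Surface tension of random hives and weighted perfect matchings on hexagonal lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the surface tension $\sigma$ of Knutson--Tao hives at every Hessian. A periodic hive is used as a system of edge weights on a hexagonal lattice, and the partition functions of perfect matchings yield an exact formula for the volume of the polytope of periodic hives. We deduce that $\sigma$ is given by the maximum of $\int\log\det D^2u$ over a class of convex functions on a triangle, and we solve this problem in terms of a linear conduction problem with three electrodes. It follows that $\sigma$ is strictly convex, and that $e^{-\sigma(1,1,1)}=6e^{-3/2}$.
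\end{abstract}

\maketitle

\section{Introduction}

A \emph{hive} is a real function on the triangular lattice such that, in each unit rhombus, the sum of the values at the obtuse vertices is at least the sum at the acute vertices. Integer hives in a triangle count the multiplicities in a product of two Schur functions~\cite{KT}. Up to Vandermonde factors, the volume of the set of real hives with given boundary values is the density of the spectrum of a sum of two independent, unitarily invariant Hermitian matrices with given spectra.

The large scale behavior of random hives is governed by a \emph{surface tension} $\sigma(s_0,s_1,s_2)$, where $s_i$ is the average slack in the inequalities for rhombi of the $i$th orientation. It was introduced by Narayanan~\cite{Na}. Narayanan and Sheffield~\cite{NS} proved a large deviation principle for the spectrum of a sum of two matrices, with a rate function expressed through $\sigma$. Concentration and a limit shape are known for hives with GUE boundary values; see~\cite{NST,Na2}. The function $\sigma$ is convex by the Brunn--Minkowski inequality. Two basic problems remained open: to compute it, and to decide whether it is strictly convex. Bounds and numerical approximations were obtained by Gangopadhyay and Narayanan~\cite{GN}. When one of the three families of inequalities is dropped, hives become Gelfand--Tsetlin patterns, whose surface tension is explicit; see~\cite{ST,Jo}. As far as we know, no value of $\sigma$ with all $s_i$ finite had been determined. The related model of square-triangle tilings was studied by a non-rigorous Bethe ansatz in~\cite{Wi,Ka}.

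In this paper we solve both problems. Our setup resembles the approach of Boutillier and Li~\cite{BL} to weighted perfect matchings. They read a matching row by row as an interlacing sequence, put variable weights on one direction of edges, and study the partition function as a function of these weights; on their contracting lattices it is given by a Schur function. We close up the rows of the hexagonal lattice and take the weights from the hive itself. The partition functions are then toric analogues of Schur functions, as in~\cite{ILP}. The rows can be chosen in three directions, and at zero temperature the terms with one particle per row detect the three families of hive inequalities.

These partition functions are the Hamiltonians of the integrable system of Goncharov and Kenyon~\cite{GK}. Using results of Kenyon and Okounkov~\cite{KO}, Fock~\cite{Fo}, and Boutillier, Cimasoni and de Tili\`ere~\cite{BCT}, we integrate out the angle variables. This shows that the ground state energies form a convex function whose Monge--Amp\`ere masses are distributed according to Lebesgue measure. We then prove that
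\[
-\sigma(s)=\frac12+\max\int_\Delta\log\det D^2u,
\]
where $\Delta$ is the standard triangle with barycentric coordinates $p_0,p_1,p_2$, and $u$ ranges over convex functions with $-s_ip_i\le u\le0$ for all $i$. The Euler--Lagrange equation is Abreu's equation~\cite{Ab}, which we linearize by Donaldson's form of the Joyce construction~\cite{Do}. The resulting formula for $\sigma$ is Theorem~\ref{main}. Zero temperature limits of dimer spectral curves also appear in~\cite{BB}. A different link between hives and plane curves, in which the hive gives the coefficients of the curve, is due to Speyer~\cite{Sp}.

The sections are arranged in the following way. In Section~\ref{sec:cb}, we express the hive inequalities through perfect matchings. In Section~\ref{sec:vol}, we prove the exact volume formula. In Section~\ref{sec:var}, we solve the variational problem. In Section~\ref{sec:st}, we prove the formula for $\sigma$ and its strict convexity. In Section~\ref{sec:ex}, we work out a small torus and evaluate $\sigma(1,1,1)$.

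\section{Combinatorics}\label{sec:cb}

In this section, we attach to each function on a discrete torus a convex function on a triangle. Its slopes at the three sides control the hive inequalities.

\subsection{Periodic Hives}

Let $e_0,e_1,e_2$ be unit vectors with sum zero. For $n\ge3$, let $\TT_n$ be the triangular lattice they generate, taken modulo $ne_1$ and $ne_2$. The edge $e=\{x,x+e_i\}$ has \emph{type} $i$. The edges of type $i$ form $n$ disjoint cycles of length $n$, called the \emph{rows of type $i$}. For $h:\TT_n\to\RR$ put $T_ih(x)=h(x+e_i)$. The \emph{gap} of $h$ at $e$ is
\begin{equation}\label{gap}
\begin{aligned}
G_h(e)&=h(x)+h(x+e_i)-h(x-e_j)-h(x-e_l)\\
&=(1-T_j^{-1})(1-T_l^{-1})h(x),\qquad\{i,j,l\}=\{0,1,2\}.
\end{aligned}
\end{equation}
All functions $h$ below have mean zero.

\begin{definition}[\cite{Na,NS}]
For $s\in\RR_{>0}^3$, let $\cP_n(s)$ be the set of $h$ such that $s_i+G_h(e)\ge0$ for every $i$ and every edge $e$ of type $i$. Let $|\cP_n(s)|$ be its Euclidean volume in dimension $n^2-1$. The \emph{surface tension} is
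\[
\sigma(s)=-\lim_{n\to\infty}n^{-2}\log|\cP_n(s)|.
\]
\end{definition}

Consider the antisymmetric operator
\[
J=(T_0-1)(T_1-1)(T_2-1)=\sum_i(T_i-T_i^{-1}).
\]
Let $L_i$ be the space of mean zero functions constant on each row of type $i$. By Fourier analysis, the kernel of $J$ on mean zero functions is the orthogonal sum $L=L_0\oplus L_1\oplus L_2$. Its orthogonal complement $W$ has dimension $2g$, where $g=(n-1)(n-2)/2$. The form $\Omega(h,h')=\langle h,Jh'\rangle$ is symplectic on $W$.

The eigenvalues of $J$ on $W$ are $\prod_i(\eta_i-1)$, where the $\eta_i\ne1$ are $n$th roots of unity with product $1$. Since $\prod_{\eta\ne1}|\eta-1|=n$, the Liouville measure is
\begin{equation}\label{liou}
\Lambda:=|\Omega^g/g!|=n^{3(n-2)/2}\times(\text{Euclidean volume on }W).
\end{equation}

\subsection{Perfect Matchings and Interlacing Rows}

The dual graph of $\TT_n$ is a hexagonal lattice on a torus. We identify its edges with those of $\TT_n$. A perfect matching $M$ is then a set of edges containing exactly one side of each triangle.

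The strip between two consecutive rows of type $i$ is a cycle of $2n$ triangles, based alternately on the two rows. The edges of $M$ of type $i$ remove some of these triangles, and the others must be paired with their neighbors. This is possible if and only if the edges of $M$ on the two rows interlace, and the pairing is unique if these rows are not empty. So all rows of type $i$ carry the same number $k_i$ of edges of $M$, and $k_0+k_1+k_2=n$. We call $k=(k_1,k_2)$ the \emph{sector} of $M$. The sectors are the lattice points of $n\Delta$, where
\[
\Delta=\{p=(p_1,p_2):p_0,p_1,p_2\ge0\},\qquad p_0=1-p_1-p_2 .
\]
Let $\cI_n$ be the set of the $g$ interior lattice points of $n\Delta$. Define the energy of a matching and the ground state energy of a sector by
\[
E_h(M)=\sum_{\{x,y\}\in M}\bigl(h(x)+h(y)\bigr),\qquad c_h(k)=\min_{M\text{ in sector }k}E_h(M).
\]

\begin{lemma}\label{gauge}
For each $i\in\{0,1,2\}$, we have $E_h(M)=\sum_{e\in M\text{ of type }i}G_h(e)$.
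\end{lemma}

\begin{proof}
Assign to each triangle the value of $h$ at the vertex opposite to its side of type $i$. Subtract from the energy of each edge the values assigned to its two triangles. An edge of type $i$ is left with $G_h(e)$, and any other edge with $0$. The total amount subtracted along $M$ is $2\sum_xh(x)=0$.
\end{proof}

Hence, for each of the three choices of rows, the partition function $\sum_Me^{-E_h(M)}$ of a sector is a weighted sum over cyclically interlacing sequences. It is the toric counterpart of the sum which the branching rule identifies with a Schur function in~\cite{BL}. By Lemma~\ref{gauge}, $c_h$ vanishes on the boundary of $n\Delta$. By~\eqref{gap}, adding an element of $L_i$ to $h$ changes only gaps of type $i$, so $c_h$ depends only on the projection of $h$ to $W$.

Let $u_h$ be the largest convex function on $\Delta$ with $u_h(k/n)\le n^{-2}c_h(k)$ for all $k$. It vanishes on $\partial\Delta$. For a convex function $u$ vanishing on $\partial\Delta$, put $\lambda_i(u)=\sup_{p_i>0}(-u/p_i)$.

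\begin{lemma}\label{slope}
We have
\[
\lambda_i(u_h)=-\frac1n\sum_{\ell}\min_{e\in\ell}G_h(e),
\]
where $\ell$ runs over the rows of type $i$.
\end{lemma}

\begin{proof}
Let $m$ be the sum of the minima. Lemma~\ref{gauge} gives $c_h(k)\ge k_im$, so $u_h\ge p_im/n$. Any choice of one edge per row interlaces, and so comes from a perfect matching. Choosing minimizing edges gives equality in some sector with $k_i=1$.
\end{proof}

\subsection{Monge--Amp\`ere Masses}

For a convex function $u$ on $\Delta$ and a Borel set $B$ in the interior, let $\mu_u(B)$ be the area of the set of subgradients of $u$ at points of $B$. We use the following standard facts; see~\cite[Chapter 2]{Fi}, and~\cite{Mc} for the last one.
\begin{enumerate}
\item[(M1)] Every finite measure on the interior of $\Delta$ is $\mu_u$ for a unique continuous convex $u$ vanishing on $\partial\Delta$. Vague convergence of measures of bounded mass is equivalent to uniform convergence of these functions.
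\item[(M2)] If $\mu_u\le\mu_v$ in an open set and $u\ge v$ on its boundary, then $u\ge v$ in that set.
\item[(M3)] $\mu_{u+v}\ge\mu_u+\mu_v$.
\item[(M4)] The absolutely continuous part of $\mu_u$ has density $\det D^2u$, where $D^2u$ is the almost everywhere defined Hessian.
\end{enumerate}
For $A\in\RR_{\ge0}^{\cI_n}$, let $u[A]$ be the function given by (M1) for the measure $n^{-2}\sum_kA_k\delta_{k/n}$. Then $u_h=u[A(h)]$, where $A_k(h)$ is the area of the polygon
\[
S_k(h)=\{B\in\RR^2:\ k\cdot B-c_h(k)\ge q\cdot B-c_h(q)\text{ for all sectors }q\}.
\]
The map $h\mapsto A(h)$ is positively homogeneous of degree $2$.

\section{Volume of the Hive Polytope}\label{sec:vol}

In this section, we show that $h\mapsto A(h)$ sends $\Lambda$ to Lebesgue measure, and deduce a formula for $|\cP_n(s)|$. We first work at positive temperature.

Fix generic positive edge weights $K^*_e$, and for $h\in W$ put
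\begin{equation}\label{wts}
K_e=K^*_e\,e^{-h(x)-h(y)},\qquad e=\{x,y\}.
\end{equation}
The alternating product of these weights along a zigzag path (one of the $3n$ strips above) does not depend on $h$, by telescoping. In logarithmic coordinates, the gauge classes of positive weights with these zigzag products form an affine space of dimension $(n^2+1)-(3n-1)=2g$. The alternating product around the hexagon $x$ is a constant times $e^{Jh(x)}$. Therefore \eqref{wts} identifies $W$ with this space.

Let $Z_k$ be the partition function of the sector $k$ for the weights \eqref{wts}. Let $P(z,w)=\sum_k\pm Z_kz^{k_1}w^{k_2}$ be the determinant of the Kasteleyn matrix. The \emph{spectral curve} is $\{P=0\}$, and its \emph{amoeba} is its image under $(\log|z|,\log|w|)$. The \emph{Ronkin function} $N(B)$ is the average of $\log|P|$ over $|z|=e^{B_1}$, $|w|=e^{B_2}$; it is convex. For $k\in\cI_n$, let $\widetilde S_k(h)$ be the component, possibly empty, of the complement of the amoeba on which $\nabla N=k$. Let $\widetilde A_k(h)$ be its area.

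\begin{theorem}[\cite{KO,Fo,BCT}]\label{cited}\mbox{}
\begin{enumerate}
\item As $h$ ranges over $W$, the spectral curves are all the Harnack curves of degree $n$ with fixed points on the three coordinate lines. The areas $\widetilde A$ map the smooth ones diffeomorphically onto $\RR_{>0}^g$. For such a curve, the boundary of $\widetilde S_k$ is the image of a compact real oval $O_k$.
\item The gauge classes in $W$ with a given smooth spectral curve are parametrized bijectively by $t\in\RR^g/\ZZ^g$, through Fock's weights
\[
K_e=\frac{K^0_e}{\theta(t+d(x))\,\theta(t+d(y))},\qquad e=\{x,y\}.
\]
Here $\theta$ is the Riemann theta function for the holomorphic differentials normalized on the ovals $O_k$, $d:\TT_n\to\RR^g/\ZZ^g$ is the discrete Abel map, and $K^0_e$ does not depend on $t$.
\item For $e=\{x,y\}$ with $y=x+e_i$, and with a sign independent of $e$,
\[
\oint_{O_k}K_e\frac{\partial P}{\partial K_e}\,\frac{dz}{zw\,\partial_wP}=\pm\frac{\partial}{\partial t_k}\log\frac{\theta(t+d(y))}{\theta(t+d(x))}.
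\]
\end{enumerate}
\end{theorem}

Part (1) is from~\cite{KO}. Part (2) combines the spectral transform of~\cite{KO} with~\cite{Fo,BCT}. In part (3), the integrand is the form denoted by $K_{\mathrm{w,b}}\,g_{\mathrm{b,w}}$ in~\cite{BCT}. Fay's identity writes it as a normalized differential of the third kind plus a combination of the normalized holomorphic differentials, whose coefficients are the right hand side.

The next lemma says that the areas are action variables; compare~\cite{GK,GI}.

\begin{lemma}\label{action}
The push-forward of $\Lambda$ under $\widetilde A$ is Lebesgue measure on $\RR_{\geq0}^g$.
\end{lemma}

\begin{proof}
The $h$ with singular spectral curve lie in a proper analytic subset of $W$, which is a null set. On its complement we use the smooth bijective parametrization by $(\widetilde A,t)$. By Theorem~\ref{cited}(2), $\partial h/\partial t_k$ is the projection to $W$ of $X_k(x)=\partial_{t_k}\log\theta(t+d(x))$.

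We have $\widetilde A_k=\pm\oint_{O_k}\log|w|\,dz/z$. Under a variation $\delta h$, at fixed $z$, we have $\delta\log w=-\delta P/(w\partial_wP)$. So Theorem~\ref{cited}(3) gives
\begin{align*}
\delta\widetilde A_k&=\pm\sum_{x,i}\bigl(\delta h(x)+\delta h(x+e_i)\bigr)\bigl(X_k(x+e_i)-X_k(x)\bigr)\\
&=\pm\Omega(\delta h,\partial h/\partial t_k).
\end{align*}
Thus $\Omega$ equals $\sum_k\pm d\widetilde A_k\wedge dt_k$ plus terms in $d\widetilde A_k\wedge d\widetilde A_q$. Hence $\Lambda=d\widetilde A\,dt$, and the torus of $t$ has volume $1$.
\end{proof}

\begin{proposition}\label{trop}
The push-forward of $\Lambda$ under $A$ is Lebesgue measure on $\RR_{\ge0}^g$.
\end{proposition}

\begin{proof}
Fix $n$, and let $\beta\to\infty$ and $h_\beta\to h$. For the weights given by $\beta h_\beta$ we have $\beta^{-1}\log Z_k\to-c_h(k)$. By Mahler's inequalities, $N(B)$ differs from $\max_q(\log Z_q+q\cdot B)$ by at most a constant depending on $n$. Therefore
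\[
\beta^{-1}N(\beta B)\longrightarrow\max_q\bigl(q\cdot B-c_h(q)\bigr)
\]
uniformly in $B$. The points of $\widetilde S_k$ minimize $N(B)-k\cdot B$. So $\beta^{-1}\widetilde S_k(\beta h_\beta)$ eventually lies in any neighborhood of the set of minimizers of the limit minus $k\cdot B$. This set is the compact convex set $n\,\partial u_h(k/n)$, of area $A_k(h)$.

Conversely, for $B$ in a compact subset of the interior of $S_k(h)$, the monomial $k$ eventually exceeds the sum of all the others in modulus on the torus over $\beta B$. Then $\beta B\in\widetilde S_k(\beta h_\beta)$. We conclude that $\beta^{-2}\widetilde A(\beta h)\to A(h)$ locally uniformly, and that $A$ is continuous.

If $A(h)=0$, then $u_h=0$, so $\sum_\ell\min_\ell G_h=0$ for the rows of type $0$ by Lemma~\ref{slope}. The gaps of type $0$ have sum zero, so they are constant on each row. This means that $Jh=0$. Hence $A$ does not vanish on the unit sphere of $W$, and $|\widetilde A(h)|\ge c|h|^2$ for all large $h\in W$.

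Let $F$ be continuous with compact support. Lemma~\ref{action} and scaling give
\[
\int_WF\bigl(\beta^{-2}\widetilde A(\beta h)\bigr)\,d\Lambda(h)=\int_{\RR^g_{\ge0}}F(A)\,dA .
\]
For $\beta\ge1$ the integrands on the left are supported in a fixed ball. Dominated convergence completes the proof.
\end{proof}

\begin{theorem}\label{volume}
For all $n\ge3$ and $s\in\RR_{>0}^3$,
\[
|\cP_n(s)|=\Bigl(\frac{n^{n-1}}{n!}\Bigr)^3\int_{\RR_{\ge0}^g}\ \prod_{i=0}^2\bigl(s_i-\lambda_i(u[A])\bigr)_+^{n-1}\,dA .
\]
\end{theorem}

\begin{proof}
Fix $h\in W$, and let $\varphi_i\in L_i$. The function $h+\varphi_0+\varphi_1+\varphi_2$ is in $\cP_n(s)$ if and only if
\[
y_\ell:=s_i+\min_{e\in\ell}G_h(e)+2\varphi_i(\ell)-\varphi_i(\ell-1)-\varphi_i(\ell+1)\ge0
\]
for each $i$ and each row $\ell$ of type $i$. By Lemma~\ref{slope}, the $y_\ell$ of type $i$ range over a simplex with sum $m_i=n(s_i-\lambda_i(u_h))$. Its volume is $\sqrt n\,(m_i)_+^{n-1}/(n-1)!$.

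The second difference has determinant $n^2$ on mean zero functions on $\ZZ/n\ZZ$, and the norm of $\varphi_i$ on $\TT_n$ is $\sqrt n$ times its norm on $\ZZ/n\ZZ$. So the admissible $\varphi_i$ have volume $n^{n/2-2}(m_i)_+^{n-1}/(n-1)!$. Multiply over $i$ and integrate over $h$, using~\eqref{liou} and Proposition~\ref{trop}.
\end{proof}

\section{The Variational Problem}\label{sec:var}

In this section, we maximize the functional
\[
I(u)=\int_\Delta\log\det D^2u\,dp
\]
over the set $\cU(s)$ of convex functions on $\Delta$ with $-s_ip_i\le u\le0$ for $i=0,1,2$. These functions vanish on $\partial\Delta$ and are uniformly Lipschitz. So $\cU(s)$ is compact, the masses of the $\mu_u$ are bounded, and $I(u)\in[-\infty,\infty)$.

\subsection{A Conduction Problem with Three Electrodes}

For $\rho\in\RR_{>0}^3$, consider the following map of degree $3$ from the upper half plane $\HH$ to itself:
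\[
\zeta(z)=\rho_0z-\frac{\rho_1}{z}-\frac{\rho_2}{z-1}=H+\mathbf ir=Re^{\mathbf i\vartheta}.
\]
Its poles are $z_0=\infty$, $z_1=0$ and $z_2=1$. They cut the real line into three intervals. Let $\Gamma_i$ be the one not adjacent to $z_i$. On each $\Gamma_i$, the function $H$ increases from $-\infty$ to $\infty$. With $*$ the Hodge star, so that $*dH=dr$, we study bounded solutions on $\HH$ of
\begin{equation}\label{pde}
d(r*d\omega)=0.
\end{equation}

Rotating $\HH$ about the real axis turns \eqref{pde} into the equation $\operatorname{div}(\gamma\nabla\omega)=0$ in $\RR^3$, where
\[
\gamma=\rho_0+\rho_1|z|^{-2}+\rho_2|z-1|^{-2}.
\]
A line in $\RR^3$ has zero capacity. So bounded solutions are smooth up to the $\Gamma_i$, and the maximum principle and Harnack's inequality apply there too.

Near a pole, we use $(H,r)$ as cylindrical coordinates instead. Then \eqref{pde} is Laplace's equation outside a ball of $\RR^3$. Hence there is an expansion, which may be differentiated,
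\begin{equation}\label{mult}
\omega=b_0+b_1R^{-1}+b_2R^{-2}\cos\vartheta+O(R^{-3}).
\end{equation}

\begin{definition}\label{electrodes}
Let $\omega_j$ be the bounded solution of \eqref{pde} which tends to $1$ at $z_j$ and to $0$ at the other two poles. Let $C_{ij}$ be the coefficient of $R^{-1}$ in the expansion of $\omega_j$ at $z_i$. Put
\[
s_l(\rho)=\frac{C_{ij}}{2(C_{01}C_{02}+C_{01}C_{12}+C_{02}C_{12})},\qquad\{i,j,l\}=\{0,1,2\}.
\]
\end{definition}

The functions $\omega_j$ exist by exhaustion, with barriers $\mathrm{const}/R$, and are unique by the maximum principle. They are positive and sum to $1$. So $C_{ij}>0$ for $i\ne j$, and $\sum_jC_{ij}=0$. Green's formula shows that $C_{ij}=C_{ji}$, and that $\sum_ia_i\omega_i$ has energy $\int r|\nabla\omega|^2=2\sum_{i<j}C_{ij}(a_i-a_j)^2$. By the Dirichlet principle this energy is nondecreasing and homogeneous of degree $1$ in $\rho$, hence continuous. The definition of $s=s(\rho)$ is equivalent to
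\begin{equation}\label{star}
C_{ij}=\frac{s_l}{2(s_0s_1+s_0s_2+s_1s_2)}.
\end{equation}

\begin{lemma}\label{onto}
The map $\rho\mapsto s(\rho)$ is onto $\RR_{>0}^3$.
\end{lemma}

\begin{proof}
Normalize $\sum_i\rho_i=1$. We claim that $\min_is_i\le C\sqrt{\rho_l}\,s_l$ when $\rho_l$ is small, where $C$ denotes absolute constants. The map $z\mapsto1/(1-z)$ permutes the poles and the $\rho_i$ cyclically. So we may assume that $\rho_0\ge1/3$ and $\{j,l\}=\{1,2\}$.

Fix a large $R_0$. Comparison with $R_0/R$ shows that the minimum of $\omega_j$ on the arc $\{R=R_0\}$ around $z_0$ is at most $C_{0j}/R_0$. Away from $z_1$ and $z_2$, the conductivity $\gamma$ is bounded above and below. Harnack's inequality then gives $\omega_j\le CC_{0j}$ on $\{|z-z_l|=1/2\}$.

Inside this sphere, $\omega_j\le CC_{0j}f$, where $f$ is the solution equal to $1$ on the sphere and to $0$ at $z_l$. The coefficient of $R^{-1}$ in $f$ is half its energy. A test function which rises linearly between the radii $\sqrt{\rho_l}$ and $2\sqrt{\rho_l}$ bounds this energy by $C\sqrt{\rho_l}$. Thus $s_0/s_l=C_{lj}/C_{0j}\le C\sqrt{\rho_l}$, as claimed.

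Now fix $s^*\in\RR^3_{>0}$. Cover the triangle $\{\sum\rho_i=1,\ \rho_i\ge\epsilon\}$ by the three closed sets $F_l$ on which $s_l/s_l^*=\min_is_i/s_i^*$. For small $\epsilon$, the set $F_l$ misses the side $\rho_l=\epsilon$. By the Knaster--Kuratowski--Mazurkiewicz lemma, the three sets have a common point. There $s(\rho)$ is proportional to $s^*$, and it remains to rescale $\rho$.
\end{proof}

\subsection{Mapping from the Upper Half Plane to the Triangle}

Fix $\rho$ and put $s=s(\rho)$. Let $\nu_0=(-1,-1)$, $\nu_1=(1,0)$ and $\nu_2=(0,1)$ be the gradients of $p_0,p_1,p_2$. Following the construction in~\cite{Do}, define two maps $\xi,p:\HH\to\RR^2$ by
\begin{equation}\label{joyce}
\xi=-\sum_js_j\omega_j\nu_j,\qquad dp_1=-r*d\xi_2,\qquad dp_2=r*d\xi_1.
\end{equation}
The forms are closed by \eqref{pde}, so $p$ is defined up to an additive constant.

\begin{lemma}\label{diffeo}
For a suitable constant, $p$ is an orientation preserving diffeomorphism from $\HH$ onto the interior of $\Delta$. There is $u\in\cU(s)$, smooth in the interior, such that $\nabla u(p)=\xi$ and $\det D^2u(p)=r^{-2}$. Moreover $\lambda_i(u)=s_i$.
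\end{lemma}

\begin{proof}
We first show that a nonconstant combination $f=\sum a_i\omega_i$ has no critical point in $\HH$. By the maximum principle, each component of $\{f>c\}$ or of $\{f<c\}$ contains a neighborhood of a pole. So there are at most three such components. Around a critical point of level $c$, the sign of $f-c$ alternates in at least four sectors, because its leading Taylor term is a harmonic polynomial. Two sectors of the same sign would thus lie in one component. A loop joining them through the critical point would enclose a component of the opposite sign, which is impossible.

Since the three points $s_i\nu_i$ are not collinear, it follows that $d\xi_1\wedge d\xi_2$ never vanishes. The same holds for $dp_1\wedge dp_2=r^2d\xi_1\wedge d\xi_2$.

By \eqref{star} and $\sum_j\nu_j=0$, the coefficient of $R^{-1}$ in $\xi$ at $z_i$ is
\[
\sum_{j\ne i}C_{ij}(s_i\nu_i-s_j\nu_j)=\tfrac12\nu_i.
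\]
We have $r*d(R^{-1})=d\cos\vartheta$. So as $R\to\infty$, the image under $p$ of the arc of radius $R$ around $z_i$ converges, with error $O(R^{-1})$, to a segment parametrized linearly by $\cos\vartheta$. For $i=2,0,1$, which is the positive order along $\partial\HH$, the displacements are $(1,0)$, $(-1,1)$ and $(0,-1)$. On each $\Gamma_i$ the map $p$ is constant, because $r=0$.

Compactify $\HH$ by the three $\Gamma_i$ and three arcs at the poles. We can choose the constant so that $p$ sends the arc at $z_i$ to the side $\{p_i=0\}$, and $\Gamma_i$ to the vertex $\{p_i=1\}$. The boundary then winds once around $\partial\Delta$. The Jacobian has constant sign, so by the degree formula it is positive, each interior point of $\Delta$ has one preimage, and exterior points have none. As $p$ is open, it is the required diffeomorphism.

By \eqref{joyce}, $d\xi_1\wedge dp_1+d\xi_2\wedge dp_2=0$, so $\xi=\nabla u(p)$ for some $u$. Its Hessian has determinant $r^{-2}$. Its first diagonal entry is positive, since $d\xi_1\wedge dp_2=r\,d\xi_1\wedge*d\xi_1$. Thus $u$ is convex and Lipschitz. Its gradient tends to $-s_i\nu_i$ at the open side $\{p_i=0\}$. So $u$ is constant on $\partial\Delta$, and we take this constant to be $0$. Convexity then gives $\lambda_i(u)=s_i$.
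\end{proof}

We now identify $\HH$ with the interior of $\Delta$. Let $D_R=\{|\zeta|<R\}$. For large $R$ it is bounded by three arcs around the poles and by parts of the $\Gamma_i$.

\subsection{The Maximum}

\begin{proposition}\label{opt}
The function $u$ of Lemma~\ref{diffeo} maximizes $I$ on $\cU(s)$, and
\begin{equation}\label{value}
I(u)=\lim_{R\to\infty}\Bigl[\sum_{i=0}^2s_i\int_{\Gamma_i\cap\{|H|<R\}}\omega_i\,dH-\log 2R\Bigr]\in\RR .
\end{equation}
\end{proposition}

\begin{proof}
We first compute $I(u)=-2\int\log r\,dp$. Let $\chi=p\cdot\xi-u$, so that $d\chi=p\cdot d\xi$ and $p_1dp_2-p_2dp_1=r*d\chi$. Since $dr\wedge*d\chi=-d\chi\wedge dH$, we obtain
\[
2\log r\;dp_1\wedge dp_2=d\bigl[\log r\,(p_1dp_2-p_2dp_1)+\chi\,dH\bigr].
\]
Apply Stokes' formula on $D_R$.

On the arcs around $z_1$ and $z_2$ we have $\chi=O(R^{-2})$ and $p_1dp_2-p_2dp_1=O(R^{-1})\,d\vartheta$. They contribute $o(1)$.

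On the arc around $z_0$ we have $\chi=s_0-\frac1{2R}+O(R^{-2})$ and $p_1dp_2-p_2dp_1=(\frac12\sin\vartheta+O(R^{-1}))\,d\vartheta$. It contributes $(\log2R-1)+(1-2Rs_0)+o(1)$.

On $\Gamma_i$ we have $\chi=s_0\omega_0-s_i\omega_i$. The sum of $\omega_0$ over the three preimages of $\zeta$ is a bounded axisymmetric harmonic function on $\RR^3$, the branch circles being removable. So it equals $1$. Hence the $\Gamma_i$ contribute $2Rs_0-\sum_is_i\int\omega_i\,dH$.

Adding these terms gives \eqref{value}. The limit is finite by \eqref{mult}, because $\sum_i\sum_{j\ne i}s_iC_{ij}=1$ by \eqref{star}.

Now let $v\in\cU(s)$ and $U=(D^2u)^{-1}$. By concavity of $\log\det$,
\[
\log\det D^2v-\log\det D^2u\le\operatorname{tr}\bigl(UD^2(v-u)\bigr)\quad\text{a.e.}
\]
For a function $\varphi$ with partial derivatives $\varphi_1,\varphi_2$ in $p$, put
\[
\Theta_\varphi=r^2(\varphi_1\,d\xi_2-\varphi_2\,d\xi_1)+2\varphi\,dH .
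\]
By \eqref{joyce}, $d(r^2)\wedge(\varphi_1d\xi_2-\varphi_2d\xi_1)=2\,dr\wedge*d\varphi=-2\,d\varphi\wedge dH$. Therefore
\[
d\Theta_\varphi=r^2(d\varphi_1\wedge d\xi_2-d\varphi_2\wedge d\xi_1)=\operatorname{tr}(UD^2\varphi)\,dp_1\wedge dp_2 .
\]
By mollification, Stokes' formula holds for $\varphi=v-u$ on $D_R\cap\{r>\eta\}$ for almost all $R$ and $\eta$, with the Hessian of $v$ taken as a measure. The singular part of this measure is positive semidefinite. The term on $\{r=\eta\}$ tends to $0$ with $\eta$, since $\varphi$ is Lipschitz and vanishes at the vertices. It thus suffices to prove that $\limsup_{R\to\infty}\int\Theta_{v-u}\le0$ on each of the three arcs.

By symmetry, consider the arc around $z_2$. There $\xi_1=-mR^{-2}\cos\vartheta+O(R^{-3})$ for some $m$. By \eqref{joyce}, $p_2=mR^{-1}\sin^2\vartheta+O(R^{-2})$, so $m\ge0$. On the arc,
\[
\Theta_\varphi=\Bigl[O(1)\,\varphi_1-\bigl(m\sin^3\vartheta+O(R^{-1})\bigr)\varphi_2-2R\varphi\sin\vartheta\Bigr]d\vartheta .
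\]
Take $\varphi=v+s_2p_2$. It is convex, Lipschitz, nonnegative, and zero on $\{p_2=0\}$. Hence $\varphi_2\ge\varphi/p_2\ge0$, and $\varphi_1\to0$ for each $\vartheta\in(0,\pi)$. By dominated convergence, $\limsup\int\Theta_\varphi\le0$. For $\varphi=u+s_2p_2$ we have $\nabla\varphi=O(R^{-1})$ and $\varphi=O(R^{-2})$, so $\int\Theta_\varphi\to0$. Subtracting the two completes the proof.
\end{proof}

\section{Surface Tension}\label{sec:st}

In this section, we let $n\to\infty$ in Theorem~\ref{volume} and obtain our main result.

\begin{theorem}\label{main}
Let $s\in\RR_{>0}^3$. There exists $\rho$ with $s(\rho)=s$. For any such $\rho$, with $\omega_i$ as in Definition~\ref{electrodes},
\begin{align*}
-\sigma(s)&=\frac12+\max_{u\in\cU(s)}\int_\Delta\log\det D^2u\,dp\\
&=\frac12+\lim_{R\to\infty}\Bigl[\sum_{i=0}^2s_i\int_{\Gamma_i\cap\{|H|<R\}}\omega_i\,dH-\log2R\Bigr].
\end{align*}
\end{theorem}

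We need a barrier near the boundary of $\Delta$. Put $p_{\min}=\min_ip_i$.

\begin{lemma}\label{barrier}
There is an absolute constant $c>0$ such that, if $0\le A_k\le c\,\epsilon^2(k/n)_{\min}^6$ for all $k\in\cI_n$, then $u[A]\ge-\epsilon\,p_{\min}$.
\end{lemma}

\begin{proof}
By scaling we take $\epsilon=1$. Let $S=\sum_i1/p_i$ and $v=-1/S$, so that $0\ge v\ge-p_{\min}$. In a direction $\eta$ with $\sum_i\eta_i=0$, the second derivative of $v$ is
\[
\frac2{S^3}\sum_{i<j}\frac1{p_ip_j}\Bigl(\frac{\eta_i}{p_i}-\frac{\eta_j}{p_j}\Bigr)^2\ge c_1p_{\min}^3|\eta|^2,
\]
because the largest and the smallest $\eta_i$ have opposite signs. For $p=k/n$, use this bound in the disc of radius $1/(4n)$ around $p$, and convexity outside it. For every other grid point $q$ we get
\[
v(q)-v(p)-\nabla v(p)\cdot(q-p)\ge c_2p_{\min}^3|q-p|/n .
\]
Let $\hat v\ge v$ be the convex envelope of the values of $v$ on the grid. Its subgradients at $p$ contain a disc of radius $c_2p_{\min}^3/n$. With $c=\pi c_2^2$, (M2) gives $u[A]\ge\hat v$.
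\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\rho$ be given by Lemma~\ref{onto}, and let $u$ be the maximizer in Proposition~\ref{opt}. Only the first equality remains to be proved.

Let $\cA_n(s)=\{A:u[A]\in\cU(s)\}$, so that $\cA_n(\tau s)=\tau^2\cA_n(s)$. The integrand in Theorem~\ref{volume} vanishes outside $\cA_n(s)$. It is at most $\prod_is_i^{n-1}$, and it is at least $\prod_i(s_i/n)^{n-1}$ on $\cA_n((1-1/n)s)$. Therefore
\[
\log|\cP_n(s)|=\log|\cA_n(s)|+O(n\log n).
\]

\emph{Upper bound.} Let $\mathcal K$ be the weak closure of $\{\mu_v:v\in\cU(s)\}$ among measures on the closed triangle. It is compact. By (M1) and (M4), the absolutely continuous part of any $\mu\in\mathcal K$ has density $f=\det D^2v$ for some $v\in\cU(s)$. Given $\epsilon>0$, there is a continuous $\varphi>0$ on $\Delta$ with
\[
\int\varphi\,d\mu-\int\log\varphi\,dp\le\tfrac12+I(u)+\epsilon .
\]
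Indeed, take $1/f$ truncated to $[1/M,M]$ with $M$ large, set it equal to $1/M$ on a null set carrying the singular part of $\mu$, and apply Lusin's theorem. Here $\frac12$ is the area of $\Delta$.

Put $b=\int\varphi\,d\mu+\epsilon$. The set of $A$ with $\int\varphi\,d\mu_{u[A]}<b$ has volume at most
\[
\int_{\RR^g_{\ge0}}e^{n^2b-\sum_k\varphi(k/n)A_k}\,dA=\exp\Bigl(n^2\Bigl(b-\int\log\varphi\,dp+o(1)\Bigr)\Bigr).
\]
Finitely many of the open sets $\{\mu':\int\varphi\,d\mu'<b\}$ cover $\mathcal K$. Hence
\[
\limsup_{n\to\infty} n^{-2}\log|\cA_n(s)|\le\tfrac12+I(u).
\]

\emph{Lower bound.} Let $f=\det D^2u$ and $Q=\{p_{\min}\ge\delta\}$. Write $A=A'+A''$, where $A'$ consists of the coordinates with $k/n\in Q$.

Choose the $A'_k$ independent and exponential with means $f(k/n)$. By the law of large numbers, $\mu_{u[A']}$ converges weakly in probability to $f\mathbf 1_Q\,dp$. By (M1) and (M2), $u[A']$ converges uniformly in probability to a function which is at least $u$. So with probability tending to $1$,
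\begin{equation}\label{good}
u[A']\ge-(s_i+\epsilon)p_i,\qquad i=0,1,2,
\end{equation}
on $Q$. Since $\mu_{u[A']}$ vanishes off $Q$, (M2) extends \eqref{good} to $\Delta$. Also, $n^{-2}$ times the logarithm of the joint density of $A'$ converges in probability to $-\int_Q(1+\log f)$. So the set of $A'$ satisfying \eqref{good} has volume at least $\exp\bigl(n^2\int_Q(1+\log f)-o(n^2)\bigr)$.

Let $A''$ range over the box in Lemma~\ref{barrier}, restricted to $k/n\notin Q$. By (M2) and (M3),
\[
u[A]\ge u[A']+u[A'']\ge-(s_i+2\epsilon)p_i .
\]
Thus $A\in\cA_n(\tau s)$ with $\tau=1+2\epsilon/\min_is_i$. As $2g/n^2\to1$, we obtain
\[
\liminf_{n\to\infty}\frac{\log|\cA_n(s)|}{n^2}\ge\int_Q(1+\log f)+\int_{\Delta\setminus Q}\log(c\epsilon^2p_{\min}^6)-\log\tau .
\]
Both $\log f$ and $\log p_{\min}$ are integrable. Let $\delta\to0$ and then $\epsilon\to0$.
\end{proof}

\begin{corollary}\label{strict}
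The surface tension $\sigma$ is strictly convex on $\RR_{>0}^3$.
\end{corollary}

\begin{proof}
Let $u,u'$ be the maximizers constructed above for $s\ne s'$, and let $0<\alpha<1$. They are distinct, since $\lambda_i(u)=s_i$ and $\lambda_i(u')=s'_i$. Both vanish on $\partial\Delta$, so their Hessians differ on an open set. The function $\alpha u+(1-\alpha)u'$ lies in $\cU(\alpha s+(1-\alpha)s')$. By strict concavity of $\log\det$, its value of $I$ exceeds $\alpha I(u)+(1-\alpha)I(u')$.
\end{proof}

\begin{remark}
The variational problem of~\cite{NS} minimizes, over continuum hives with given boundary values, the integral of $\sigma$ at the absolutely continuous part of the Hessian. By Corollary~\ref{strict}, when the minimum is finite, all minimizers have the same Hessian almost everywhere. We do not prove that their singular parts agree.
\end{remark}

\section{Examples}\label{sec:ex}

In this section, we check the normalization in Proposition~\ref{trop} by hand, and evaluate Theorem~\ref{main} for equal parameters.

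\subsection{The torus with $n=3$}

Here $g=1$. The space $W$ consists of the functions taking values $h_0,h_1,h_2$, with sum zero, on the three classes of the proper $3$-coloring of $\TT_3$. We have $\Omega=\pm27\,dh_1\wedge dh_2$. With $m=\max_ih_i$, we find $c_h(1,1)=-9m$ and $A(h)=\frac32(9m)^2$. The triangle $\{\max_ih_i\le m\}$ has measure $27\cdot\frac92m^2$ under $\Lambda$, which is the same number.

\subsection{Equal parameters}

\begin{corollary}
For $\tau>0$ we have $e^{-\sigma(\tau,\tau,\tau)}=6e^{-3/2}\tau$.
\end{corollary}

\begin{proof}
By scaling we take $\tau=1$. Let $\rho_0=\rho_1=\rho_2$. Then $\zeta$ is invariant under $z\mapsto1/(1-z)$. In a disc coordinate $Z$ centered at the fixed point, $\zeta=\mathbf ia(1+Z^3)/(1-Z^3)$ for some $a>0$, up to a real constant which does not affect \eqref{value}. Write $Z^3=e^{-t-\mathbf i\phi}$ with $\phi\in\RR/6\pi\ZZ$. Then $(t,\phi)$ are toroidal coordinates on a triple cover of $\RR^3$ branched along a circle. Following Sommerfeld~\cite{So}, put
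\[
\omega=\frac{\sqrt{\cosh t-\cos\phi}}{3\pi}\int_t^\infty\frac{\sinh(\alpha/3)}{\cosh(\alpha/3)-\cos(\phi/3)}\,\frac{d\alpha}{\sqrt{\cosh\alpha-\cosh t}} .
\]
Expanding the Poisson kernel writes $\omega$ as a series of the toroidal harmonics $\sqrt{\cosh t-\cos\phi}\;Q_{|j|/3-1/2}(\cosh t)\,e^{\mathbf ij\phi/3}$, where $Q$ is the Legendre function. So $\omega$ solves \eqref{pde} for $0<t<\infty$. It is positive, and its sum over $\phi,\phi+2\pi,\phi+4\pi$ is
\[
\frac{\sqrt{\cosh t-\cos\phi}}{\pi}\int_{\cosh t}^\infty\frac{dx}{(x-\cos\phi)\sqrt{x-\cosh t}}=1.
\]
Thus $\omega$ is bounded, and $Z=0$ is removable. It tends to $0$ at the poles $\phi=2\pi,4\pi$, and hence to $1$ at the pole $\phi=0$. So it is one of the $\omega_i$.

The corresponding $\Gamma_i$ is $t=0$, $\phi=3\pi-6\psi$ with $|\psi|<\pi/6$, and there $H=a\tan3\psi$. The substitution $y=\sinh(\alpha/6)$ gives
\[
\omega=\frac{2\cos3\psi}{\pi}\int_0^\infty\frac{dy}{(y^2+\cos^2\psi)(4y^2+3)}=\frac2{\sqrt3}\cos\psi-1 .
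\]
Hence $C_{ij}=\lim_{\psi\to\pi/6}H\omega=a/(3\sqrt3)$ for $i\ne j$. By \eqref{star}, $s=(1,1,1)$ corresponds to $C_{ij}=1/6$, that is, to $a=\sqrt3/2$.

At $H=R$ we have $\sin\psi=y_R=\frac12-\frac1{4R}+O(R^{-2})$. Integrating by parts and putting $y=\sin\psi$, we get
\begin{align*}
3\int_{|H|<R}\omega\,dH&=1+6\int_0^{y_R}\Bigl(-1+\frac{1/3}{1-y^2}+\frac{2/3}{1-4y^2}\Bigr)dy+o(1)\\
&=\log12R-2+o(1).
\end{align*}
Theorem~\ref{main} gives $-\sigma(1,1,1)=\frac12+\log6-2$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Ab} M. Abreu, \emph{K\"ahler geometry of toric varieties and extremal metrics}, Internat. J. Math. 9 (1998).
\bibitem{BB} T. Berggren and A. Borodin, \emph{Crystallization of the Aztec diamond}, arXiv:2410.04187.
\bibitem{BCT} C. Boutillier, D. Cimasoni and B. de Tili\`ere, \emph{Minimal bipartite dimers and higher genus Harnack curves}, Probab. Math. Phys. 4 (2023); arXiv:2112.12622.
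\bibitem{BL} C. Boutillier and Z. Li, \emph{Limit shape and height fluctuations of random perfect matchings on square-hexagon lattices}, Ann. Inst. Fourier 71 (2021); arXiv:1709.09801.
\bibitem{Do} S. K. Donaldson, \emph{A generalised Joyce construction for a family of nonlinear partial differential equations}, J. G\"okova Geom. Topol. 3 (2009).
\bibitem{Fi} A. Figalli, \emph{The Monge--Amp\`ere equation and its applications}, EMS, 2017.
\bibitem{Fo} V. V. Fock, \emph{Inverse spectral problem for GK integrable system}, arXiv:1503.00289.
\bibitem{GN} A. Gangopadhyay and H. Narayanan, \emph{On the randomized Horn problem and the surface tension of hives}, preprint, 2024.
\bibitem{GI} T. George and G. Inchiostro, \emph{Dimers and Beauville integrable systems}, preprint, 2022.
\bibitem{GK} A. B. Goncharov and R. Kenyon, \emph{Dimers and cluster integrable systems}, Ann. Sci. \'Ec. Norm. Sup\'er. 46 (2013).
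\bibitem{ILP} R. Inoue, T. Lam and P. Pylyavskyy, \emph{Toric networks, geometric $R$-matrices and generalized discrete Toda lattices}, Comm. Math. Phys. 347 (2016).
\bibitem{Jo} S. G. G. Johnston, \emph{Continuous Kasteleyn theory for the bead model}, preprint, 2022.
\bibitem{Ka} P. A. Kalugin, \emph{The square-triangle random-tiling model in the thermodynamic limit}, J. Phys. A 27 (1994).
\bibitem{KO} R. Kenyon and A. Okounkov, \emph{Planar dimers and Harnack curves}, Duke Math. J. 131 (2006).
\bibitem{KT} A. Knutson and T. Tao, \emph{The honeycomb model of $GL_n(\mathbb C)$ tensor products I}, J. Amer. Math. Soc. 12 (1999).
\bibitem{Mc} R. J. McCann, \emph{A convexity principle for interacting gases}, Adv. Math. 128 (1997).
\bibitem{Na} H. Narayanan, \emph{Random discrete concave functions on an equilateral lattice with periodic Hessians}, preprint, 2020.
\bibitem{Na2} H. Narayanan, \emph{On the limit of random hives with GUE boundary conditions}, preprint, 2025.
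\bibitem{NS} H. Narayanan and S. Sheffield, \emph{Large deviations for random hives and the spectrum of the sum of two random matrices}, Ann. Probab. 52 (2024).
\bibitem{NST} H. Narayanan, S. Sheffield and T. Tao, \emph{Sums of GUE matrices and concentration of hives from correlation decay of eigengaps}, Probab. Theory Related Fields 190 (2024).
\bibitem{ST} D. Shlyakhtenko and T. Tao, \emph{Fractional free convolution powers}, Indiana Univ. Math. J. 71 (2022).
\bibitem{So} A. Sommerfeld, \emph{\"Uber verzweigte Potentiale im Raum}, Proc. London Math. Soc. 28 (1897).
\bibitem{Sp} D. E. Speyer, \emph{Horn's problem, Vinnikov curves, and the hive cone}, Duke Math. J. 127 (2005).
\bibitem{Wi} M. Widom, \emph{Bethe ansatz solution of the square-triangle random tiling model}, Phys. Rev. Lett. 70 (1993).
\end{thebibliography}

\end{document}
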